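# Almost all quadratic twists of an abelian variety have minimal Selmer rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any abelian variety over any number field. We prove that for 100% of its quadratic twists, each absolutely irreducible constituent of the 2-adic Tate module has Selmer rank at most one, and has Selmer rank zero unless it is symplectic. There is no hypothesis on torsion, isogenies or endomorphisms. This determines, up to parity, the typical Galois module structure of the rational Selmer group of a twisted elliptic curve over an arbitrary fixed Galois extension.

## 1. Introduction

Let $F$ be a number field. There are $\asymp H$ quadratic characters $\chi$ of $G_F$ whose conductor has norm at most $H$. *Almost all* means all but $o(H)$ of them.

Paterson [P] asks for the average rank of $E(K)$ when $K$ is fixed and $E$ varies over $\mathbb Q$. He also asks how the answer depends on $K$, and studies which Galois modules occur in $E(K)$. The expected answer is the minimalist conjecture: ranks are almost always as small as parity allows. We prove the Selmer group form of this conjecture in quadratic twist families, for every $K$ and for every abelian variety.

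### Previous results

* For curves ordered by height, Paterson bounds the average rank over Galois $p$-extensions $K$ of $\mathbb Q$ or of a multiquadratic field, for $p\le5$. His bound is $O([K:\mathbb Q]\,\omega(\Delta_K))$. In twist families, 2-Selmer ranks over $K$ can already be typically unbounded for quadratic $K$ [MP].
* Smith [S2] proves that the average rank in the quadratic twist family of any abelian variety is bounded. He proves minimality in [S1, S2] under restrictions on the submodules, automorphisms and cohomology of the 2-torsion.
* In [S3], Smith removes these restrictions for elliptic curves over $\mathbb Q$. Recent preprints [O, BT] add converse theorems to reach Goldfeld's conjecture for those curves. Over general number fields, [S3] leaves open even some elliptic curves, including those with complex multiplication over $F$, and says that "it is unclear how to proceed".
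* For certain abelian varieties with extra endomorphisms, the distribution of 2-Selmer groups is found in [BFM].

### New results

Write $s(A)$ for the corank of $\mathrm{Sel}_{2^\infty}(A/F)$, so that $\operatorname{rank}A(F)\le s(A)$.

**Theorem 1.** *Let $A/F$ be an $F$-simple abelian variety and put $D=\mathrm{End}_F(A)\otimes\mathbb Q$. For almost all $\chi$:*

1. *if $D$ is a totally real field, then $s(A^\chi)\le[D:\mathbb Q]$;*
2. *if $D$ has Albert type II, then $s(A^\chi)\le\frac12[D:\mathbb Q]$ and $A^\chi(F)$ is finite;*
3. *if $D$ has type III or IV, then $s(A^\chi)=0$.*

In particular, if $\mathrm{End}_F(A)=\mathbb Z$, then almost all twists have rank at most one, whatever the dimension of $A$. The same holds for every elliptic curve over every number field.

**Theorem 2.** *Let $K/F$ be Galois with finite group $G$, and let $E/F$ be an elliptic curve with $\mathrm{End}_K(E)=\mathbb Z$. For almost all $\chi$, an irreducible representation $\rho$ of $G$ occurs in*
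$$\mathrm{Hom}(\mathrm{Sel}_{2^\infty}(E^\chi/K),\mathbb Q_2/\mathbb Z_2)\otimes\overline{\mathbb Q}_2$$
*at most once if $\rho$ is orthogonal, and not at all otherwise. The limsup of the average rank of $E^\chi(K)$ is at most $\sum_{\rho\text{ orthogonal}}\dim\rho$.*

This bound does not depend on the ramification of $K$. If $|G|$ is odd, the only orthogonal $\rho$ is the trivial one. So for every $E/\mathbb Q$ and every Galois $K/\mathbb Q$ of odd degree, almost all twists gain no rank in $K$.

Both theorems follow from a statement about arbitrary 2-adic representations. Let $L/\mathbb Q_2$ be finite, and let $S$ be a finite set of places containing those above $2$ and $\infty$. Let $V$ be an $L$-representation of $G_F$ unramified outside $S$. For $v\in S$, fix a local character $\chi_v$ of order at most two and a subspace $\mathcal L_v\subset H^1(F_v,V\otimes\chi_v)$.

For $\chi$ with these local components, let $\mathrm{Sel}(V^\chi)\subset H^1(F,V\otimes\chi)$ consist of the classes that lie in $\mathcal L_v$ for $v\in S$ and are unramified elsewhere. For $V'=V^*(1)$, use the conditions $\mathcal L_v^\perp$.

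**Theorem 3.** *Let $V$ be absolutely irreducible. For almost all such $\chi$:*

1. *if $V\not\cong V'$, then $\mathrm{Sel}(V^\chi)=0$ or $\mathrm{Sel}(V'^\chi)=0$;*
2. *if $V$ has a nonzero symmetric equivariant pairing into $L(1)$ and the $\mathcal L_v$ are isotropic, then $\mathrm{Sel}(V^\chi)=0$;*
3. *if $V$ has a nonzero alternating equivariant pairing into $L(1)$ and the $\mathcal L_v$ are isotropic, then $\dim\mathrm{Sel}(V^\chi)\le1$.*

For example, take a newform of any even weight and trivial character. The central 2-adic Bloch–Kato Selmer group of almost every quadratic twist has dimension at most one.

We do not prove the 2-parity conjecture, and we obtain no error term. Our results do not address Paterson's question for the family of all curves ordered by height.

### Method

Grids, cubes of twists, closed sets and the use of bilinear character sums are Smith's ideas [S1]. We also use his moment bound [S2, Theorem 2.6]. The other inputs are standard. Three steps remove the restrictions.

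* Each case of Theorem 3 is reduced to excluding a single Selmer class in an orthogonal representation. We work in a lattice generated by that class, which extends the isogeny trick of [S3].
* We then have to control a diagonal value of the Cassels–Tate pairing, where the usual relation modulo 2 degenerates. We prove a reciprocity law modulo 4 using a Heisenberg group. Quadratic refinements from such groups go back to Zarhin and to Poonen–Rains [PR]. Symmetric pairings also arise in the work of Koymans–Pagano–Shusterman [KPS] over $\mathbb F_q(T)$.
* A box norm estimate converts this law into cancellation.

## 2. Reduction to one class

Put $\Gamma=G_F$, and let $\Gamma_\Sigma$ be its maximal quotient unramified outside $\Sigma$. Choose decomposition groups $D_v$. For $v\notin S$, choose a Frobenius element $\varphi_v\in D_v$ and a lift $\tau_v\in D_v$ of a generator of tame inertia.

Cochains are continuous, and $du(\sigma,\rho)=u(\sigma)+\sigma u(\rho)-u(\sigma\rho)$. Fix a generator of $\mathbb Z_2(1)$. Write $e(t)=\exp(2\pi it)$, and write $\mathbb E$ for an average. We order characters by the norm $h(\chi)$ of the product of their ramified primes outside $S$. This differs from the norm of the conductor by a bounded factor.

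**Theorem 4.** *Let $W$ be a direct sum of absolutely irreducible $L$-representations unramified outside $S$, with a nonzero symmetric equivariant pairing into $L(1)$. Give $W$ isotropic local conditions $\mathcal L_v$ that are stable under $\mathrm{Aut}_\Gamma(W)$. For almost all $\chi$, every class in $\mathrm{Sel}(W^\chi)$ comes from $H^1(F,W_0^\chi)$ for some proper subrepresentation $W_0$.*

*Proof of Theorem 3.* Suppose the conclusion fails at $\chi$.

* In case 1, take $W=V\oplus V'$ and a pair of nonzero Selmer classes.
* In case 2, take $W=V$ and a nonzero Selmer class.
* In case 3, take $W=V\oplus V$ and a pair of independent Selmer classes.

In cases 1 and 3, pair $(w_1,w_2)$ with $(w_1',w_2')$ by $\langle w_1,w_2'\rangle+\langle w_1',w_2\rangle$. The hypotheses of Theorem 4 hold. The chosen class has nonzero image in every irreducible quotient of $W$, so it does not come from a proper subrepresentation. ∎

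Sections 2–8 prove Theorem 4. Let $O$ be the ring of integers of $L$. By the Jordan–Zassenhaus theorem, there are finitely many stable $O$-lattices $C\subset W$ up to $\mathrm{Aut}_\Gamma(W)$. Fix representatives.

For each representative, scale the pairing to a pairing $B_C$ whose values on $C$ generate $O(1)$. Compose $B_C$ with each coordinate $O\to\mathbb Z_2$ for a fixed basis of $O$. This gives a finite list $\mathscr C$ of pairs $(C,B)$, where $B:C\times C\to\mathbb Z_2(1)$ is symmetric.

Let $K_0/F$ be a finite Galois extension, unramified outside $S$, that trivializes all the modules $C/4C$. Let $K_1$ be its maximal elementary abelian 2-extension unramified outside $S$. Fix a finite set $\Gamma_0\subset\Gamma$ mapping onto $\mathrm{Gal}(K_1/F)$.

**Lemma 2.1.** *Let $\Sigma\supset S$ be finite. A finite quotient of $\Gamma_\Sigma$ in which $G_{K_0}$ has 2-group image is generated by $\Gamma_0$ and the $\tau_v$ with $v\in\Sigma\setminus S$.*

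*Proof.* Enlarge the quotient so that it maps onto $\mathrm{Gal}(K_1/F)$. Let $P$ be the image of $G_{K_0}$, and let $U$ be the subgroup generated by the stated elements. Since $U$ maps onto $\mathrm{Gal}(K_0/F)$, the image of $U\cap P$ in the Frattini quotient of $P$ is stable under $\Gamma$. It therefore contains all inertia groups outside $S$. It also maps onto $\mathrm{Gal}(K_1/K_0)$, so it is the whole Frattini quotient. Hence $U\supset P$. ∎

By splitting into finitely many families, **we fix the values of $\chi$ on $\Gamma_0$**. By Lemma 2.1, $\chi$ is now determined by its ramified primes outside $S$.

## 3. Selmer groups of lattices

For $v\notin S$, put $\mathcal L_v=H^1_{\rm ur}(F_v,W^\chi)$. If $\chi$ ramifies at such a $v$, then $\tau_v$ acts by $-1$, so $H^0(F_v,W^\chi)=H^1(F_v,W^\chi)=0$.

For a stable $\mathbb Z_2$-lattice $C$, let $\mathrm{Sel}(\chi,C)\subset H^1(F,W^\chi/C)$ consist of the classes that lie in the image of $\mathcal L_v$ at every $v$. This is a cofinitely generated $\mathbb Z_2$-module. Put
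$$T(\chi,C)=\prod_{v\notin S,\ \chi\text{ ramified at }v}\#(C/2C)^{D_v}.$$
The first-moment case of [S2, Theorem 2.6] gives
$$\sum_{h(\chi)\le H}\frac{\#\mathrm{Sel}(\chi,C)[2]}{\max_{C'}\,T(\chi,C')/T(\chi,C)}\ll H,\tag{3.1}$$
where $C'$ runs over the stable lattices between $C$ and $\frac12C$.

**Lemma 3.1.** *For each $C$ there is an $m_0$ such that*
$$\sum_{h(\chi)\le H}\#\bigl(2^{m_0}\mathrm{Sel}(\chi,C)\bigr)[2]\ll H.$$

*Proof.* We follow Smith. Since $W$ is semisimple over $\mathbb Q_2$, its stable $\mathbb Z_2$-lattices fall into finitely many isomorphism classes. Choose representatives $C_j$. For each $\chi$, some $C_j$ maximizes $T(\chi,\cdot)$, and for this lattice the denominator in (3.1) is $1$.

For a fixed large $m_0$, scalar multiplications give maps $\mathrm{Sel}(\chi,C)\to\mathrm{Sel}(\chi,C_j)\to\mathrm{Sel}(\chi,C)$ with composite $2^{m_0}$. Thus $2^{m_0}\mathrm{Sel}(\chi,C)$ is a subquotient of $\mathrm{Sel}(\chi,C_j)$, and its 2-torsion is no larger. ∎

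For $(C,B)\in\mathscr C$, we recall the Cassels–Tate pairing [F], with cup products formed using $B$. Let $y,y'$ be Selmer cocycles on $\Gamma_\Sigma$. Lift $y'$ to a $W$-valued cochain $\tilde y'$, and lift $y'|_{D_v}$ to a cocycle $y'_v$ with class in $\mathcal L_v$. Since $H^3(\Gamma_\Sigma,\mu_{2^\infty})=0$, we can solve $d\zeta=y\cup d\tilde y'$. Set
$$\langle y,y'\rangle=\sum_{v\in\Sigma}\operatorname{inv}_v\bigl(\zeta+y\cup(\tilde y'-y'_v)\bigr).\tag{3.2}$$
This is a bilinear pairing on $\mathrm{Sel}(\chi,C)$, independent of all choices, including $\Sigma$. Independence of $\zeta$ is Brauer reciprocity, and independence of $y'_v$ follows from isotropy.

**Lemma 3.2.** *Let $m\ge3$. If $2^my=0$ and $2^{m-3}\langle y,y\rangle\ne0$, then $\mathrm{Sel}(\chi,C)$ has a cyclic summand of order $2^j$ with $|j-m|\le2$.*

*Proof.* Otherwise $2^{m-3}y$ is an 8-torsion element in a sum of divisible groups and cyclic groups of order at least $2^{m+3}$. It is then divisible by $2^m$, so it pairs trivially with $y$. ∎

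## 4. Grids and character sums

Put $\ell=\log\log H$. Divide the primes outside $S$ into blocks. A prime of norm at most $\log H$ is a block by itself. Larger primes are grouped by norm into consecutive intervals $(y,(1+1/\log H)y]$.

A *grid* is a product $X=X_1\times\dots\times X_r$ of distinct blocks in increasing order. We identify its points with squarefree ideals. Call it *regular* if it contains an ideal of norm at most $H$ and, with a fixed large implied constant,
$$r=\ell+O(\ell^{3/4}),\qquad\log\log Np=i+O(\ell^{3/4})\quad(p\in X_i).$$

All but $o(H)$ squarefree ideals prime to $S$ and of norm at most $H$ lie in regular grids. Indeed, only $O(H\ell/\log H)$ of them have two prime factors in one block. The displayed estimates follow from Turán's variance bound $O(\ell)$ for the number of prime factors below a threshold, applied at $\ell^{1/4}$ thresholds.

Regular grids are disjoint, and their points have norm at most $2H$. From now on all grids are regular. Call a quantity *tiny* if it is $O(\exp(-(\log H)^c))$ for some $c>0$, uniformly in the grid. A tiny quantity remains tiny after multiplication by $\exp(r^{O(1)})$.

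Fix $\varepsilon>0$. For $i\ge\varepsilon r$, the lower endpoint $y_i$ of $X_i$ satisfies $\log y_i=(\log H)^{i/r+o(1)}$, and the prime ideal theorem gives $|X_i|\gg y_i/(\log H)^2$.

**Lemma 4.1.** *Let $j\ge\varepsilon r$ and $i\ge j+\varepsilon r$. Let $F'/F$ have bounded degree, and let $\psi_a:G_{F'}\to\{\pm1\}$ be distinct characters indexed by $a\in A\subset X_j$. Suppose that, outside $S$, the field $F'$ and each $\psi_a$ ramify above boundedly many primes, all in $X_1\cup\dots\cup X_j$. Then for $|\alpha_a|\le1$,*
$$\mathbb E_{b\in X_i}\,1_{\varphi_b\in G_{F'}}\Bigl|\frac1{|X_j|}\sum_{a\in A}\alpha_a\psi_a(\varphi_b)\Bigr|^2$$
*is tiny.*

*Proof.* Each contributing $b$ determines a prime of $F'$ of the same norm. Regard the $\psi_a$ as Hecke characters, extend the sum to all ideals of $F'$ of norm at most $2y_i$, and expand the square.

A diagonal term is $\ll y_i(\log H)^{O(1)}$. An off-diagonal term is $\ll y_j^{O(1)}y_i^{1-c}$ for some $c>0$, by the convexity bound for Hecke $L$-functions. The average is therefore
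$$\ll(\log H)^{O(1)}\bigl(|X_j|^{-1}+y_j^{O(1)}y_i^{-c}\bigr).\qquad∎$$

**Lemma 4.2.** *There is a $\delta\in(0,1)$ such that all but a proportion $o(1)$ of the points $x\in X$ have the following property. Suppose a quadratic character $\psi$ of $G_{K_0}$ is unramified outside $S\cup\{x_1,\dots,x_r\}$ and is ramified above some $x_i$. Then, for more than $\delta r$ indices $j$, some prime of $K_0$ above $x_j$ does not split in $\psi$.*

*Proof.* Fix a set $I$ of at most $\delta r$ indices, and fix $i\in I$. Given $(x_j)_{j\in I}$, call $\psi$ a *candidate* if it is unramified outside $S\cup\{x_j:j\in I\}$ and $i$ is its largest ramified index. There are $e^{O(|I|+1)}$ candidates. Say that $p$ *detects* $\psi$ if some prime above $p$ is inert in $\psi$.

We claim there are a constant $c>0$, independent of $\delta$, and a range of at least $r/9$ indices with the following property. Outside a tiny proportion of the tuples $(x_j)_{j\in I}$, every candidate is detected by a proportion at least $c$ of $X_j$, for every $j\notin I$ in the range.

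Given the claim, the probability that some candidate is detected by no $x_j$ with $j\notin I$ is at most $e^{O(\delta r+1)}(1-c)^{(1/9-\delta)r}$ plus a tiny quantity. There are at most $re^{O(\delta\log(1/\delta)r)}$ pairs $(I,i)$, so the lemma follows for small $\delta$.

*Suppose $i\le r/2$.* Use the range $j\ge3r/4$. The logarithm of the conductor norm of $\psi$ is at most $(\log H)^{1/2+o(1)}$, while $\log y_j\ge(\log H)^{3/4+o(1)}$. By the prime ideal theorem for Hecke characters [IK, Theorems 5.13 and 5.35], a proportion at least $\frac12-o(1)$ of the primes of $K_0$ with norm in the $j$th interval have $\psi=-1$. An exceptional zero can only increase this proportion. Almost all these primes have degree one, which proves the claim in this case.

*Suppose $i>r/2$.* Use the range $r/8\le j\le r/4$. Let $X_j^+$ consist of the $p\in X_j$ that split completely in $K_0$ and lie below a principal prime $(\pi_p)$, with $\pi_p$ a square at every place above $S$. By Chebotarev's theorem in a fixed ray class field, $X_j^+$ is a positive proportion of $X_j$.

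Outside $S$, a candidate ramifies at a nonempty set $\mathfrak Q$ of primes above $q=x_i$ and at a set $\mathfrak Q'$ above the other coordinates in $I$. Fix those coordinates and $\mathfrak Q'$. Hilbert reciprocity gives
$$\psi((\pi_p))=\alpha_p\prod_{\mathfrak q\in\mathfrak Q}\Bigl(\frac{\pi_p}{\mathfrak q}\Bigr),$$
where $\alpha_p=\pm1$ is independent of $q$.

Let $\mathfrak q_0$ be the prime of $K_0$ determined by $D_q$, and let $F'$ be its decomposition field. List $\mathfrak Q$ without repetition as $\{g^{-1}\mathfrak q_0:g\in R\}$. The product above equals $\psi_p(\varphi_q)$, where $\psi_p$ is the quadratic character of $G_{F'}$ attached to
$$\prod_{g\in R}N_{K_0/F'}(g\pi_p).$$
This is a nonempty product of distinct conjugates of $\pi_p$. So, outside $S$, the character $\psi_p$ ramifies above $p$ and nowhere else.

There are boundedly many pairs $(F',R)$. Lemma 4.1 and Chebyshev's inequality show that, outside a tiny proportion of the $q$, at least a quarter of $X_j^+$ detects $\psi$. A union bound over $j$ and $\mathfrak Q'$ proves the claim. ∎

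## 5. Labels and cubes

Fix $(C,B)\in\mathscr C$, an integer $m\ge5$, and a grid $X$. Put
$$k=m-1,\qquad n=m+1.$$
Implied constants may depend on $m$. Let $X^*\subset X$ consist of the points $x$ that are the ramification set of a character $\chi_x$ in our family.

A *label* $\gamma$ consists of:

* elements $u_g\in C/2^mC$ for $g\in\Gamma_0$;
* elements $c_i\in C/2^mC$ for $1\le i\le r$;
* for each $v\in S$, the reduction $u_v$ modulo $2^m$ of a cocycle in $Z^1(D_v,C\otimes\chi_v)$ with class in $\mathcal L_v$.

The labels form a group $\mathcal G$ of order $e^{O(r)}$. A point $x\in X^*$ *realizes* $\gamma$ if some $u\in Z^1(\Gamma_{S\cup x},C^{\chi_x}/2^m)$ satisfies
$$u(g)=u_g\ \ (g\in\Gamma_0),\qquad u|_{D_v}=u_v\ \ (v\in S),\qquad u(\sigma)=c_i-\sigma c_i\ \ (\sigma\in D_{x_i}).$$
Such a $u$ is unique, by Lemma 2.1. The labels realized by $x$ form a subgroup $\mathcal G(x)$. The class $y=[2^{-m}u]$ lies in $\mathrm{Sel}(\chi_x,C)[2^m]$, and we put
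$$J_\gamma(x)=2^{m-3}\langle y,y\rangle.$$

To form a *cube*, choose $n$ coordinates, renumber them $1,\dots,n$, and fix all the others. Choose $o_i\ne x_i$ in $X_i$ for $i\le n$. The vertex $x^\omega$, for $\omega\in\{0,1\}^n$, has $i$th coordinate $o_i$ if $\omega_i=0$ and $x_i$ if $\omega_i=1$. Let $\Sigma$ consist of $S$ and the primes occurring in the vertices.

A subset of $X$ is *closed* if, whenever it contains all but one vertex of a cube, it contains the last vertex too.

Let $M=C[t_1,\dots,t_n]/(t_i^2-1)$. View its elements as functions on the cube through $t_i\mapsto(-1)^{\omega_i}$. Let $P_M$ consist of the elements whose values all lie in $2^mC$. Checking on monomials gives:

$$\text{the alternating sum of an element of }M\text{ over an }m\text{-dimensional face lies in }2^mC.\tag{5.1}$$

**Lemma 5.1.** *The set of points realizing $\gamma$ is closed. On a cube in this set, the cocycles at the vertices are the values of a single cocycle $\mathbf u\in Z^1(\Gamma_\Sigma,M/P_M)$, for the action on $M$ defined below.*

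*Proof.* Suppose all vertices except possibly $(1,\dots,1)$ realize $\gamma$. Let $\chi_i$ be the product of the characters at $o$ and at its $i$th neighbour. It is trivial on $\Gamma_0$ and on $D_v$ for $v\in S$, and it ramifies exactly at $o_i$ and $x_i$. So every vertex, including the last, has a character in our family, namely $\chi_o\prod_i\chi_i^{\omega_i}$.

Put $t(\sigma)=\prod_{\chi_i(\sigma)=-1}t_i$, and let $\sigma$ act on $M$ by $\chi_o(\sigma)t(\sigma)\sigma$. Evaluation at each vertex is then equivariant. By (5.1), $M/P_M$ embeds in the product of the modules $C^\chi/2^m$ at the known vertices.

The product of the known cocycles sends $g\in\Gamma_0$ to the constant $u_g$. It sends $\tau_v$ to $(1-\tau_v)c_i$ for $v\in\Sigma\cap X_i$. These values lie in $M/P_M$, so all its values do, by Lemma 2.1. This defines $\mathbf u$, and hence a cocycle at the last vertex.

It remains to check that this cocycle has label $\gamma$ and is unramified at the $o_i$. Each such condition says that a certain element of $M/P_M$ vanishes at the last vertex. That element vanishes at the other vertices of some face $\omega_i=1$, so (5.1) applies. ∎

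For $g\in\Gamma_0$ and $w\in C/2C$, write $g*w=gw+u_g$. Call $\gamma$ *$\varepsilon$-good* if, in the original numbering, there are indices
$$\varepsilon r\le i_1<\dots<i_n,\qquad i_n\ge i_m+\varepsilon r,$$
together with $c\in C/2C$ and $g_0,g_1\in\Gamma_0$, such that
$$c_{i_1}\equiv\dots\equiv c_{i_k}\equiv c,\qquad B(g_0*c_{i_n}-c,\ g_1*c_{i_m}-c)\equiv1\pmod2.\tag{5.2}$$

**Proposition 5.2.** *If $\gamma$ is $\varepsilon$-good and $Y$ is a closed set of points realizing $\gamma$, then $\mathbb E_{x\in X}1_Y(x)e(J_\gamma(x))$ is tiny.*

The next two sections prove this proposition.

## 6. A reciprocity law modulo 4

Renumber $i_1,\dots,i_n$ as $1,\dots,n$. Fix the other coordinates and a base point $o\in Y$. Write
$$x=(\mathbf p,a,b),\qquad\mathbf p=(x_1,\dots,x_k),\qquad x'=(\mathbf p,a).$$
We write $c_a,c_b,t_a,t_b$ for $c_m,c_n,t_m,t_n$. Call $x$ *admissible* if $o$ and $x$ span a cube contained in $Y$.

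Call a function of $x$ *elementary* if it is a product $h_1\cdots h_n$, where $|h_i|\le1$ and $h_i$ is independent of $x_i$. Since $Y$ is closed, admissibility can be tested without the last vertex. Its indicator function is therefore elementary.

### 6.1. Heisenberg groups

Suppose $\Gamma$ acts on abelian groups $A=A_0\oplus A_1$ and $Z$, and each element preserves or swaps $A_0$ and $A_1$. Let $\Omega:A\times A\to Z$ be an equivariant alternating pairing that vanishes on each $A_i\times A_i$.

Let $\mathrm{He}(A)$ be the group generated by copies of $Z,A_0,A_1$, with $Z$ central and commutators given by $\Omega$. Its elements are uniquely of the form $sw_0w_1$, with $s\in Z$ and $w_i\in A_i$. The group $\Gamma$ acts on it, because it preserves this presentation.

Call a submodule $P\subset A$ *split* if its projections to $A_0$ and $A_1$ are orthogonal. Then the section $w_0+w_1\mapsto w_0w_1$ is an equivariant homomorphism on $P$. So the preimage of $P$ is the module $Z\times P$.

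Let $u$ be an $A$-valued 1-cochain such that $du$ takes values in a split submodule $P$. Use the same section to lift $(u(\sigma),\sigma)$ to $U(\sigma)\in\mathrm{He}(A)\rtimes\Gamma$. Define $\kappa$ by
$$U(\sigma)U(\rho)=\bigl(\kappa(\sigma,\rho),du(\sigma,\rho)\bigr)\,U(\sigma\rho).$$
By associativity, $(\kappa,du)$ is a 2-cocycle for the conjugation action
$$(s,w)\longmapsto\bigl(\sigma s+\Omega(u(\sigma),\sigma w),\ \sigma w\bigr).\tag{6.1}$$
The first coordinate of the cocycle identity is
$$d\kappa=-\Omega(u\cup du).\tag{6.2}$$

### 6.2. The cochain identity

Let $x$ be admissible. Put $N=C[t_1,\dots,t_m]/(t_i^2-1)$, and let $P_N\subset N$ consist of the elements with values in $2^mC$. Extend $B$ linearly in the $t_i$. Let $B_M$ be its coefficient of $t_1\cdots t_n$ on $M$, and let $B_N$ be its coefficient of $t_1\cdots t_m$ on $N$. Then
$$\sum_\omega(-1)^{|\omega|}B(w(\omega),w'(\omega))=2^nB_M(w,w'),\tag{6.3}$$
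and similarly for $N$, with $2^m$ in place of $2^n$. Since $B$ is symmetric,
$$\text{every nonconstant coefficient of }B(w,w)\text{ is even.}\tag{6.4}$$

Write elements of $M$ as $w=u+(1-t_b)z$, with $u,z\in N$. Then $t_b$ sends $(u,z)$ to $(u,-u-z)$, and
$$-B_M(w,w')=B_N(u,z')+B_N(z,u')+2B_N(z,z').$$
Define a pairing $\Omega=(\Omega_1,\Omega_2)$ with values in $Z=\mathbb Z/4\oplus\mathbb Z/2$ by
$$\Omega_1(w,w')=-B_M(w,w')-2B_N(z,u'),\qquad\Omega_2(w,w')=B_N(u,u').$$
It is alternating by (6.4). Applying $t_b$ to both arguments changes $\Omega_1$ to $\Omega_1+2\Omega_2$. Let $\beta(\sigma)\in\{0,1\}$ be the exponent of $t_b$ in $t(\sigma)$. Then $\Omega$ is equivariant for the action
$$\sigma(s_1,s_2)=(\mathrm{cyc}(\sigma)s_1+2\beta(\sigma)s_2,\ s_2).$$

Decompose $M=M_0\oplus M_1$ and $N=N_0\oplus N_1$ according to the exponent of $t_1$. The summands are isotropic.

The submodule $P_M$ is split. Indeed, its two projections have values in $2^{m-1}C$. Their $u$-components therefore have values in $2^{m-1}C$, and their $z$-components have values in $2^{m-2}C$. By (6.3) for $N$, the integral formulas for $\Omega_1$ and $\Omega_2$ are divisible by $2^{m-3}$ on these projections, and $m\ge5$.

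A bar denotes reduction modulo 2. Let $\bar P$ be the image of $P_N$ in $\bar N$. Since $P_N$ is spanned by the modules $C\prod_{i\le m}(1\pm t_i)$, we have
$$\bar P=\bar C\prod_{i\le m}(1+t_i).$$
Pairing an element of $\bar N$ with $\bar P$ therefore involves only its value at the base vertex.

Fix a set-theoretic section of $\bar N\to\bar N/\bar P$. The map $w\mapsto\bar u$ sends $P_M$ onto $\bar P$, so we can fix a compatible section of $M\to M/P_M$. Use it to lift the cocycle of Lemma 5.1 to a cochain, still written $\mathbf u=u+(1-t_b)z$. Section 6.1 gives a cochain $\kappa=(\kappa_1,\kappa_2)$.

Put $\Delta=\mathrm{Gal}(K_0/F)\times\langle t_1,\dots,t_m\rangle$. The cochain $\bar u$ defines a homomorphism
$$f:\Gamma\to(\bar N/\bar P)\rtimes\Delta.$$
It depends only on $x'$, because $u$ is the restriction of $\mathbf u$ to the face $\omega_n=0$. It is unramified outside
$$\Sigma'=S\cup\{o_i,x_i:i\le m\},$$
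because $u(\tau_v)$ is $0$ or $2c_i$ modulo $P_N$ at the other primes.

Form $\mathrm{He}(\bar N)$ using $\Omega_2$. The group $\mathbb G=\mathrm{He}(\bar N)\rtimes\Delta$ is an extension of the target of $f$ by
$$\mathcal K=\mathbb F_2\times\bar P.$$
The action (6.1) of $\Gamma$ on $\mathcal K$ involves only the cocycle at $o$ modulo 2. So $\mathcal K$ is a $\Gamma_S$-module independent of $x$. The obstruction to lifting $f$ to $\mathbb G$ is the cocycle
$$\xi=(\kappa_2,d\bar u)\in Z^2(\Gamma_{\Sigma'},\mathcal K),$$
which depends only on $x'$.

Define $\eta(\sigma)\in\mathrm{Hom}(\mathcal K,\mathbb F_2)$ by
$$\eta(\sigma)(s,w)=\beta(\sigma)s+B_N(z^+(\sigma),w),\qquad z^+(\sigma)=z(\sigma)+\beta(\sigma)u(\sigma).$$
At the base vertex and modulo 2, the cocycle relation for $\mathbf u$ gives
$$z^+(\sigma\rho)=z^+(\sigma)+\sigma z^+(\rho)+\beta(\rho)u(\sigma).$$
This says that $\eta$ is a cocycle for the action dual to (6.1).

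The value of $2z$ at $o$ is the difference of the values of $\mathbf u$ at $o$ and at its $n$th neighbour. So $\eta$ depends only on $b$. Since $\mathbf u(\tau_b)\equiv(1-t_b)c_b$, we have
$$\eta(\tau_b)=\lambda,\qquad\text{where }\lambda(s,w)=s+B_N(c_b,w).\tag{6.5}$$

By (6.1), $\eta\cup\xi=\beta\cup\kappa_2+B_N(z\cup du)$. The first coordinate of (6.2) reads
$$d\kappa_1+2\beta\cup\kappa_2=B_M(\mathbf u\cup d\mathbf u)+2B_N(z\cup du).$$
We obtain the main identity:
$$B_M(\mathbf u\cup d\mathbf u)\equiv d\kappa_1+2\,\eta\cup\xi\pmod4.\tag{6.6}$$

### 6.3. The functions $\psi_{x'}$

**Lemma 6.1.** *The class of $\xi$ is trivial on every $D_v$.*

*Proof.* We lift $f|_{D_v}$ to $\mathbb G$. At an unramified prime, lift Frobenius. For $v\in S$, the cocycle is the constant $u_v$, whose reduction takes values in $\bar C\subset\bar N_0\subset\mathrm{He}(\bar N)$. Also $t$ is trivial on $D_v$. So $f|_{D_v}$ lifts.

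Let $v$ be $o_i$ or $x_i$, with $i\le m$. After conjugating $f$ by $c_i$, we have $f(\tau_v)=t_i$. The translation part of $f(\varphi_v)$ is then represented by an element of $N$ that vanishes modulo $2^m$ on the face containing $v$. After changing this representative by an element of $P_N$, it vanishes there exactly. Its reduction is thus $(1+t_i)w$ for some $w\in\bar N$.

Lift $w$ to $\tilde w\in\mathrm{He}(\bar N)$. By (6.4), $B_N(w,t_iw)=0$, so $\tilde w$ commutes with $t_i(\tilde w)$. Hence $\tilde w\,t_i(\tilde w)$ is fixed by $t_i$. We obtain commuting lifts of $f(\tau_v)$ and $f(\varphi_v)$, the first of order two. These define a lift of $f|_{D_v}$. ∎

The localization sequence in étale cohomology (see [M, II.2]) gives an exact sequence
$$H^2(\Gamma_S,\mathcal K)\to H^2(\Gamma_{\Sigma'},\mathcal K)\to\bigoplus_{v\in\Sigma'\setminus S}H^2(F_v,\mathcal K).$$
Fix normalized cocycles representing the boundedly many classes in the first group. For each $x'$ occurring in an admissible $x$, choose one of these, $\xi_0$, and a cochain $\theta\in C^1(\Gamma_{\Sigma'},\mathcal K)$ such that
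$$\xi=\xi_0+d\theta.$$
Let $U:\Gamma\to\mathbb G$ be the lift of $f$ from Section 6.1, and put $\Theta=\theta U$. Then
$$\Theta(\sigma)\Theta(\rho)=\xi_0(\sigma,\rho)\Theta(\sigma\rho).\tag{6.7}$$

The submodule $P'=(1+t_a)\bar N$ is split and contains $\bar P$. The homomorphism $f$ gives an affine action $*$ of $\Gamma$ on
$$\bar N/P'=\bar C[t_1,\dots,t_k]/(t_i^2-1).$$
This action is unramified outside $S\cup\{o_i,x_i:i\le k\}$. By Lemma 2.1 it depends only on $\mathbf p$. Let $\Gamma(\mathbf p)$ be the stabilizer of $c_b$, a subgroup of bounded index. It contains $\varphi_b$ when $x$ is admissible, because the two faces $\omega_n=0$ and $\omega_n=1$ give the same cocycle in $\bar N/\bar P$.

Projection onto the first coordinate is a homomorphism $\Lambda:(\mathbb F_2\times P')\rtimes\Delta\to\mathbb F_2$. Define
$$\psi_{x'}(\sigma)=\Lambda\bigl(c_b^{-1}\Theta(\sigma)c_b\bigr)\qquad(\sigma\in\Gamma(\mathbf p)).$$
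Then
$$\psi_{x'}(\sigma)=\lambda(\theta(\sigma))+\Lambda(c_b^{-1}U(\sigma)c_b),\qquad d\psi_{x'}=\lambda\circ\xi_0.\tag{6.8}$$

Decompose $w\in\bar N/P'$ as $w_0+w_1$ according to the exponent of $t_1$. Let $Q(w)$ be the coefficient of $t_1\cdots t_k$ in $B(w_0,w_1)$.

**Lemma 6.2.** *There is an element $k_{x'}\in\mathcal K$ such that, for every $g\in\Gamma$,*
$$\psi_{x'}(g\tau_ag^{-1})=\lambda(gk_{x'})+Q(g*c_a-c_b).$$

*Proof.* We can write $\Theta(\tau_a)=k_{x'}\,c_at_ac_a^{-1}$. Since $\xi_0$ is normalized and unramified at $a$, (6.7) gives $\Theta(g\tau_ag^{-1})=\Theta(g)\Theta(\tau_a)\Theta(g)^{-1}$.

The factor $k_{x'}$ contributes $\lambda(gk_{x'})$. The other factor contributes $\Lambda(\tilde wt_a\tilde w^{-1})$, where $\tilde w=w_0w_1\in\mathrm{He}(\bar N)$ lifts $g*c_a-c_b$. Now
$$\tilde wt_a\tilde w^{-1}=w_0\cdot(1+t_a)w_1\cdot t_a(w_0)\cdot t_a.$$
Moving $t_a(w_0)$ to the left produces the commutator $B_N(w_0,(1+t_a)w_1)$. This equals $Q(g*c_a-c_b)$. ∎

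### 6.4. The sum over a cube

Put $G_{\xi_0}(x)=(-1)^{\psi_{x'}(\varphi_b)}$ if $\psi_{x'}$ has been defined using $\xi_0$ and $\varphi_b\in\Gamma(\mathbf p)$. Otherwise put $G_{\xi_0}(x)=0$.

**Proposition 6.3.** *The function*
$$x\longmapsto1_{x\text{ admissible}}\ e\Bigl(\sum_\omega(-1)^{|\omega|}J_\gamma(x^\omega)\Bigr)$$
*is a sum of $e^{O(r)}$ functions of the form $G_{\xi_0}h$, with $h$ elementary.*

*Proof.* Call the restrictions to $D_v$ of $t$ and of $\mathbf u\bmod P_M$ the *local datum* at $v$. For $v\in S$ it is fixed. For $v\in\Sigma\setminus S$ the values at $\tau_v$ are fixed, so the datum is specified by $t(\varphi_v)$ and $\mathbf u(\varphi_v)\bmod P_M$.

Each $\chi_i(\varphi_v)$ depends on at most two variables. By (5.1), $\mathbf u(\varphi_v)\bmod P_M$ is determined by its values at the vertices with $|\omega|\le n-2$. Each of those values depends on at most $n-1$ variables, counting $v$ itself.

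Partition the admissible $x$ according to $\xi_0$ and all the local data. There are $e^{O(r)}$ cells, each with elementary indicator function. Fix a cell.

Compute $J_\gamma(x^\omega)=\langle2^{m-3}y,y\rangle$ from (3.2), using the value of $2^{-m}\mathbf u$ at $\omega$ as the global lift. Choose the local lifts as functions of $v$ and the local datum. Since $m+3=n+2$, formula (6.3) gives
$$\sum_\omega(-1)^{|\omega|}J_\gamma(x^\omega)=\sum_{v\in\Sigma}\operatorname{inv}_v(\zeta+\zeta_v).$$
Here $\zeta$ is any solution of $d\zeta=\frac14B_M(\mathbf u\cup d\mathbf u)$, and $\zeta_v$ depends only on $v$ and the local datum.

By (6.6), we may take
$$\zeta=\tfrac14\kappa_1+\tfrac12\eta\cup\theta+\zeta_0,\qquad d\zeta_0=\tfrac12\eta\cup\xi_0.$$
Choose $\zeta_0$ to depend only on $b$ and to be unramified outside $S$, $b$ and the primes of the base vertex.

By Lemma 6.1 there are cochains on $D_v$ with $d\theta_v=\xi$ and $d\theta_{0,v}=\xi_0$. Choose $\theta_v$ as a function of $v$ and $f|_{D_v}$, and choose $\theta_{0,v}$ as a function of $v$. Take $\theta_v$ unramified for $v\notin\Sigma'$, and $\theta_{0,v}$ unramified for $v\notin S$. Then $\zeta+\zeta_v$ is a sum of three cocycles:
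$$\bigl(\zeta_v+\tfrac14\kappa_1+\tfrac12\eta\cup\theta_v\bigr)+\bigl(\zeta_0+\tfrac12\eta\cup\theta_{0,v}\bigr)+\tfrac12\eta\cup(\theta+\theta_v+\theta_{0,v}).$$
On our cell, their invariants behave as follows.

* The invariant of the first depends only on $v$.
* The second is unramified at $x_1,\dots,x_m$, so its invariants there vanish. The sum of its invariants depends only on $b$.
* For $v\ne b$, the third is independent of $b$, because $\eta|_{D_v}$ is fixed by the local datum.
* For $v=b$, the cocycle $\theta+\theta_b+\theta_{0,b}$ is unramified. By (6.5) and the tame formula for the local pairing, the invariant of the third is $\frac12\lambda\bigl((\theta+\theta_b+\theta_{0,b})(\varphi_b)\bigr)$. By (6.8), this differs from $\frac12\psi_{x'}(\varphi_b)$ by a function of $b$.

Exponentiating proves the proposition. ∎

## 7. Proof of Proposition 5.2

For a function $\Phi$ on $X_1\times\dots\times X_n$, the box norm is defined by
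$$\|\Phi\|^{2^n}=\mathbb E_{o,x}\prod_\omega\mathcal C^{|\omega|}\Phi(x^\omega),$$
where $\mathcal C$ is complex conjugation. Applying Cauchy–Schwarz in each variable gives $|\mathbb E\,\Phi h|\le\|\Phi\|$ for every elementary $h$.

Apply this first to $\Phi=1_Ye(J_\gamma)$ and $h=1$. Terms with some $o_i=x_i$ make a tiny contribution to $\|\Phi\|^{2^n}$. By Proposition 6.3 and a second application of the inequality, it suffices to show that $\|G\|$ is tiny for each $o\in Y$ and each $G=G_{\xi_0}$.

Given $\mathbf p^1$ and $\mathbf p^2$, put $\mathbf p^\nu=(p_1^{\nu_1},\dots,p_k^{\nu_k})$ for $\nu\in\{1,2\}^k$, and put
$$G^*(a,b)=\prod_\nu G(\mathbf p^\nu,a,b).$$
Then
$$\|G\|^{2^n}=\mathbb E_{\mathbf p^1,\mathbf p^2}\,\mathbb E_{b,b'}\bigl|\mathbb E_a\,G^*(a,b)G^*(a,b')\bigr|^2.\tag{7.1}$$
At a tiny cost, assume that $o_i,p_i^1,p_i^2$ are distinct for every $i\le k$.

Let $G_{F'}=\bigcap_\nu\Gamma(\mathbf p^\nu)$. Let $A$ be the set of $a$ for which all the $\psi_{(\mathbf p^\nu,a)}$ are defined using $\xi_0$. For $a\in A$, put
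$$\Psi_a=\sum_\nu\psi_{(\mathbf p^\nu,a)}:G_{F'}\to\mathbb F_2.$$
By (6.8), $d\Psi_a=2^k\lambda\circ\xi_0=0$, so $\Psi_a$ is a character. It is unramified outside $S$, $a$, $o_1,\dots,o_m$ and the $p_i^1,p_i^2$. Moreover,
$$G^*(a,b)=1_{a\in A}\,1_{\varphi_b\in G_{F'}}\,(-1)^{\Psi_a(\varphi_b)}.$$

We claim that $\Psi_a$ ramifies above $a$. With $g_0,g_1$ from (5.2), put
$$g_I=g_0^{-1}\Bigl(\prod_{i\in I}\tau_{p_i^1}\Bigr)g_1\qquad(I\subset\{1,\dots,k\}).$$
We evaluate $\sum_I\Psi_a(g_I\tau_ag_I^{-1})$ using Lemma 6.2.

All the $g_I$ have the same image in $\Gamma_S$, so the terms $\lambda(g_Ik_{x'})$ cancel. If $\nu_i=2$ for some $i$, the affine action for $\mathbf p^\nu$ is unramified at $p_i^1$. The $Q$-terms for that $\nu$ then cancel in pairs.

For $\nu=(1,\dots,1)$, the element $\tau_{p_i^1}$ acts by $w\mapsto c+t_i(w-c)$. Also $Q$ is invariant under the linear action of $g_0$. Therefore
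$$Q(g_I*c_a-c_b)=Q\Bigl(\bigl(\textstyle\prod_{i\in I}t_i\bigr)(g_1*c_a-c)-(g_0*c_b-c)\Bigr).$$
This is zero unless $I=\{1,\dots,k\}$. In that case it is $B(g_0*c_b-c,\,g_1*c_a-c)=1$, by (5.2). The whole sum is thus $1$, which proves the claim.

It follows that the characters $\Psi_a$ are distinct. Lemma 4.1, with $\alpha_a=G^*(a,b')$, shows that (7.1) is tiny. ∎

## 8. Proof of Theorem 4

Call $\chi$ *exceptional* if $\mathrm{Sel}(W^\chi)$ contains a class that comes from no proper subrepresentation. With $\delta$ from Lemma 4.2, put
$$\varepsilon=\frac{\delta}{5\max_{\mathscr C}|C/2C|}.$$

**Lemma 8.1.** *Fix $m\ge5$ and let $H$ be large. Suppose $x\in X^*$ has the property in Lemma 4.2 and $\chi_x$ is exceptional. Then $x$ realizes an $\varepsilon$-good label for some $(C,B)\in\mathscr C$.*

*Proof.* Choose a cocycle $u$ representing such a class. Let $\Gamma$ act affinely on $W^\chi$ by $\sigma*w=\sigma w+u(\sigma)$. Since $H^0$ and $H^1$ vanish at $x_i$, the group $D_{x_i}$ has a unique fixed point $c_i$.

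Let $C$ be the $O$-span of the differences of the points $\sigma*c_i$, over all $\sigma$ and $i$. It is bounded and stable. Moving the origin to one of the $c_i$ changes $u$ by a coboundary. After doing so, all the $c_i$ and all the values $u(\sigma)=\sigma*0$ lie in $C$. By the hypothesis on the class, $C$ spans $W$. Applying an automorphism of $W$, we may assume that $C$ is one of our fixed representatives.

We have $u(\tau_{x_i})=2c_i$, so the affine action on $C/2C$ factors through $\mathrm{Gal}(K_1/F)$. Call an orbit *popular* if it contains $c_i\bmod2$ for at least $5\varepsilon r$ indices $i$, and call those indices popular too. At most $\delta r$ indices are unpopular. Put the origin at $c_i$ for some popular index $i$.

Let $C'$ be the $O$-span of $2C$ and the points $\sigma*c_i$ with $i$ popular. It is stable and contains the values of $u$. We claim that $C'=C$.

If not, then some $c_i$ lies outside $C'$. Since $4C\subset2C'$, the restriction of $u\bmod2C'$ to $G_{K_0}$ is an equivariant homomorphism into $C'/2C'$. It vanishes on the decomposition groups above $x_j$ for every popular $j$. Its value $2c_i$ at $\tau_{x_i}$ is nonzero. Composing with a suitable functional gives a quadratic character that contradicts the property in Lemma 4.2. This proves the claim, so the popular orbits span $C/2C$ affinely over $O$.

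By the pigeonhole principle, there are $k$ indices in $[\varepsilon r,2\varepsilon r]$ for which $c_i\bmod2$ has a common value $c$. The function
$$(w,w')\longmapsto B_C(w-c,w'-c)\bmod2O$$
is nonzero and is affine in each variable. So it is nonzero at some pair of points in popular orbits. Choose $B$ to be a coordinate of $B_C$ that is odd at this pair.

Choose one index for each of the two orbits, both greater than $2\varepsilon r$ and at distance at least $\varepsilon r$ from each other. This is possible because each orbit has at least $5\varepsilon r$ indices. Since $B$ is symmetric and $\Gamma_0$ maps onto $\mathrm{Gal}(K_1/F)$, condition (5.2) holds. Thus $u\bmod2^m$ and the $c_i$ give a good label. ∎

Fix $m$ and $(C,B)$. Let $\mathcal B\subset X^*$ be the set of points that realize some good label. For every subgroup $A\subset\mathcal G$ containing a good label, choose one such label $\gamma(A)$. For $x\in\mathcal B$, put $J(x)=J_{\gamma(\mathcal G(x))}(x)$.

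Möbius inversion on the lattice of subgroups gives
$$\sum_{\mathcal G(x)=A}e(J_{\gamma(A)}(x))=\sum_{A'\supset A}\mu(A,A')\sum_{\mathcal G(x)\supset A'}e(J_{\gamma(A)}(x)).$$
Each set $\{x\in X^*:\mathcal G(x)\supset A'\}$ is closed, by Lemma 5.1, so Proposition 5.2 applies to every inner sum.

The group $\mathcal G$ has $e^{O(r^2)}$ subgroups and $e^{O(r^3)}$ chains of subgroups. The number of chains bounds $|\mu|$. Summing over $A$ therefore gives $\sum_{x\in\mathcal B}e(J(x))=o(|X|)$. Hence
$$|\mathcal B|=\sum_{x\in\mathcal B}\bigl(1-e(J(x))\bigr)+o(|X|)\le2\,\#\{x\in\mathcal B:J(x)\ne0\}+o(|X|).$$

Let $\mathcal E(H)$ be the number of exceptional $\chi$ with $h(\chi)\le H$. Sum over regular grids and apply Lemmas 4.2, 8.1 and 3.2. For every fixed $m\ge5$, we get
$$\mathcal E(H)\le2\sum_{(C,B)\in\mathscr C}\#\Bigl\{\chi:\ h(\chi)\le2H,\ \ \begin{matrix}\mathrm{Sel}(\chi,C)\text{ has a summand }\mathbb Z/2^j\\ \text{with }|j-m|\le2\end{matrix}\Bigr\}+o(H).$$

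Take $m_0\ge3$ large enough that Lemma 3.1 holds for all the lattices in $\mathscr C$. Sum the last inequality over $R$ consecutive values $m\ge m_0+3$. Each cyclic summand is counted at most five times, and each counted summand contributes to $(2^{m_0}\mathrm{Sel}(\chi,C))[2]$. Lemma 3.1 gives
$$R\,\mathcal E(H)\le O(H)+o_R(H),$$
where the first implied constant is independent of $R$. Since $R$ is arbitrary, $\mathcal E(H)=o(H)$. ∎

## 9. Proofs of Theorems 1 and 2

Let $S$ contain the places of bad reduction and, for Theorem 2, those ramified in $K$. There are finitely many choices of $(\chi_v)_{v\in S}$, and we treat each separately. We use the Bloch–Kato local conditions. These are compatible with direct sums and duality, and they compute $2^\infty$-Selmer coranks.

*Proof of Theorem 1.* Choose $L$ so that $D\otimes_{\mathbb Q}L$ is a product of matrix algebras over $L$. By Faltings' theorems,
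$$V_2A\otimes L=\bigoplus_iV_i\otimes U_i,$$
where the $V_i$ are distinct and absolutely irreducible, and the $U_i$ are the simple $D\otimes L$-modules. Thus
$$s(A^\chi)=\sum_i\dim U_i\cdot\dim\mathrm{Sel}(V_i^\chi).$$

In types I, II and III, the Rosati involution fixes the centre of $D$. The Weil pairing on $V_i\otimes U_i$ is then the tensor product of a pairing on $V_i$ and a pairing on $U_i$. The pairing on $U_i$ is symmetric in types I and II, and alternating in type III. So $V_i$ is symplectic in types I and II, and orthogonal in type III.

Theorem 3 now gives the stated bounds on $s(A^\chi)$ in these three types. In type II, $A^\chi(F)\otimes\mathbb Q$ is a $D$-vector space of $\mathbb Q$-dimension less than $[D:\mathbb Q]$, so it is zero.

In type IV, the Rosati involution is complex conjugation on the CM centre, so $V_i\not\cong V_i'$. By Theorem 3(1), it suffices to prove that
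$$\dim\mathrm{Sel}(V_i^\chi)=\dim\mathrm{Sel}(V_i'^\chi).\tag{9.1}$$
By the Greenberg–Wiles formula, the difference between the two sides is the difference between the multiplicities of $U_i$ in
$$\mathrm{Lie}(A^\chi)\otimes_{\mathbb Q}L\qquad\text{and}\qquad\Bigl(\bigoplus_{v\mid\infty}H_1(A^\chi(\bar F_v),\mathbb Q)^{D_v}\Bigr)\otimes_{\mathbb Q}L.$$
Before tensoring with $L$, both are $D$-vector spaces of $\mathbb Q$-dimension $[F:\mathbb Q]\dim A$. They are therefore isomorphic, which proves (9.1). ∎

*Proof of Theorem 2.* Choose $L$ over which all representations of $G$ are defined. Since $\mathrm{End}_K(E)=\mathbb Z$, Faltings' theorems show that $V_2E$ is absolutely irreducible over $K$. Hence the representations $V_\rho=V_2E\otimes\rho$ are absolutely irreducible and pairwise nonisomorphic, and $V_\rho'\cong V_{\rho^*}$.

By inflation–restriction, the multiplicity in the theorem is $\dim\mathrm{Sel}(V_\rho^\chi)$.

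* If $\rho$ is orthogonal, then $V_\rho$ is symplectic, and Theorem 3(3) applies.
* If $\rho$ is symplectic, then $V_\rho$ is orthogonal, and Theorem 3(2) applies.
* If $\rho$ is not self-dual, then $V_\rho$ is a constituent of a type IV factor of $\mathrm{Res}_{K/F}E$. Theorem 3(1) and (9.1) apply.

Finally, the proof of Lemma 3.1 uses only semisimplicity, so it applies to the Tate module of $\mathrm{Res}_{K/F}E$. It gives
$$\sum_{h(\chi)\le H}2^{\operatorname{rank}E^\chi(K)}\ll H.$$
By Cauchy–Schwarz, the $o(H)$ excluded twists contribute $o(H)$ to the sum of the ranks. This proves the bound on the average. ∎
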